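\documentclass[11pt]{article}

\usepackage{amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\AOA}{\mathcal{AOA}}
\newcommand{\CI}[1]{\langle\mathcal{CI}_{#1}\rangle}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\id{\operatorname{id}}
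\newcommand\Ind{\operatorname{Ind}}
\newcommand\Res{\operatorname{Res}}
\newcommand\ev{\operatorname{ev}}
\newcommand{\salpha}{\alpha^{\mathrm{s}}}
\newcommand{\sbeta}{\beta^{\mathrm{s}}}
\newcommand{\sA}{A^{\mathrm{s}}}

\title{Amenable actions of torsion-free groups on Kirchberg algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Izumi's conjecture classifies outer actions of a torsion-free amenable group on a Kirchberg algebra by bundles over the classifying space.
It was proved by Izumi and Matui for poly-$\Z$ groups and by Gabe and Szab\'o in general.
We extend this classification to amenable outer actions of non-amenable groups.
For unital Kirchberg algebras we treat all countable torsion-free groups.
For stable Kirchberg algebras we show that every bundle comes from an amenable outer action.
This action is unique up to cocycle conjugacy if the group is exact or, more generally, an iterated extension of groups that embed coarsely into a Hilbert space.
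The main step is the strong Baum--Connes conjecture for these groups with coefficients in an arbitrary separable amenable $C^*$-dynamical system.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the topological classification of group actions on Kirchberg algebras proposed by Izumi \cite{I10} and developed by Izumi and Matui \cite{IM}.
We begin with the invariant.
Let $G$ be a countable discrete group with universal bundle $EG\to BG$.
An action $\alpha$ of $G$ on a $C^*$-algebra $A$ determines a principal $\Aut(A)$-bundle
$$\cP_\alpha=(EG\times\Aut(A))/G,\qquad g\cdot(z,\gamma)=(gz,\alpha_g\circ\gamma),$$
over $BG$.
We write $[B\alpha]\in[BG,B\Aut(A)]$ for the class of its classifying map.

The action $\alpha$ is \textit{outer} if $\alpha_g$ is not inner for any $g\neq e$.
Two actions $\alpha$ and $\beta$ on $A$ are \textit{cocycle conjugate} if
$\theta\circ\beta_g\circ\theta^{-1}=\Ad u_g\circ\alpha_g$ for some $\theta\in\Aut(A)$ and some unitaries $u_g\in M(A)$ with $u_{gh}=u_g\alpha_g(u_h)$.
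They are \textit{$KK$-trivially cocycle conjugate} if this can be achieved with $KK(\theta)=KK(\id_A)$.

The conjectures in \cite{IM} are stated for amenable groups, and the stable one fails for all other torsion-free groups (Remark \ref{necessary}).
However, every group has amenable \textit{actions} on stable Kirchberg algebras \cite{OS}, and it is natural to move the amenability assumption from the group to the action.
Let $\AOA(G,A)$ be the set of amenable outer actions of $G$ on $A$.

\begin{conjecture}\label{conj s}
For a countable torsion-free group $G$ and a stable Kirchberg algebra $A$, the map
$$\cB:\AOA(G,A)/\textrm{cocycle conjugacy}\ \longrightarrow\ [BG,B\Aut(A)],\qquad [\alpha]\mapsto[B\alpha],$$
is a bijection.
\end{conjecture}

The unital version involves the stabilization
$$(\sA,\salpha)=(A\otimes\K(\ell^2(G))\otimes\K,\ \alpha\otimes\Ad\rho\otimes\id),$$
where $\rho$ is the right regular representation.
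We fix $z_0\in EG$ and take $[(z_0,\id)]$ as the base point of $\cP_{\salpha}$.

\begin{conjecture}\label{conj u}
Let $G$ be a countable torsion-free group, let $A$ be a unital Kirchberg algebra, and let $\alpha,\beta\in\AOA(G,A)$.
Then $\alpha$ and $\beta$ are $KK$-trivially cocycle conjugate if and only if some isomorphism $\cP_{\salpha}\to\cP_{\sbeta}$ preserves the base points.
\end{conjecture}

For amenable $G$ these are \cite[Conjectures 1.1 and 1.3]{IM}, and the main theorems of \cite{IM} establish them for poly-$\Z$ groups.
Meyer \cite{Me} showed, for torsion-free amenable $G$, that $\cB$ is surjective and that the bundle carries the same information as the $KK^G$-equivalence class of the action.
Gabe and Szab\'o \cite{GS} then classified amenable outer actions of arbitrary countable groups on Kirchberg algebras by $KK^G$-theory, and so settled the conjecture for amenable groups.

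The passage from bundles to $KK^G$-theory in these works rests on the Higson--Kasparov theorem \cite{HK}.
It therefore extends to groups with the Haagerup property, but it is not available for any infinite group with property (T).
The Haagerup property is assumed in the uniqueness theorem of \cite{GS} for strongly self-absorbing algebras.
It is also assumed in Gardella's recent classification of actions on stably finite algebras \cite{Ga2}, where it serves to detect $KK^G$-equivalences on finite subgroups.
We show that amenability of the action can replace the Haagerup property in this passage for the following groups.

\begin{definition}\label{polyCE}
A countable group $G$ is \textit{coarsely embeddable} if there are a map $b$ from $G$ to a Hilbert space and functions $\rho_\pm:G\to[0,\infty)$, with $\rho_-$ proper, such that
$$\rho_-(g^{-1}h)\leq\|b(g)-b(h)\|^2\leq\rho_+(g^{-1}h),\quad\forall g,h\in G.$$
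We call $G$ \textit{poly-CE of length at most $n$} if it has a subnormal series
$\{e\}=G_0\leq G_1\leq\cdots\leq G_n=G$ whose quotients $G_i/G_{i-1}$ are coarsely embeddable.
\end{definition}

Groups with the Haagerup property and exact groups are coarsely embeddable.
The latter include all hyperbolic groups and all countable linear groups (see \cite[Chapter 5]{BO} and \cite{GHW}).
There are poly-CE groups that are not coarsely embeddable \cite{AT}.

Our main results are as follows.

\begin{theorem}\label{main s}
Let $G$ be a countable torsion-free group and let $A$ be a stable Kirchberg algebra.
Then the map $\cB$ in Conjecture \ref{conj s} is well defined and surjective.
If $G$ is poly-CE, it is bijective.
\end{theorem}

\begin{theorem}\label{main u}
Conjecture \ref{conj u} holds for every countable torsion-free group and every unital Kirchberg algebra.
\end{theorem}

The unital conjecture is thus settled completely.
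In the stable case we do not prove injectivity for groups that are not poly-CE.
Corollary \ref{remaining} reduces this remaining question to the single algebra $\cO_2\otimes\K$.

For example, let $G$ be a torsion-free hyperbolic group, or a torsion-free subgroup of $SL(n,\Z)$, and let $D$ be a strongly self-absorbing Kirchberg algebra.
Then the cocycle conjugacy classes of amenable outer $G$-actions on $D\otimes\K$ correspond bijectively to the Dadarlat--Pennig cohomology group $E^1_D(BG)$ of \cite{DP}.
On $D$ itself there is exactly one class (Theorem \ref{ssa}).
We can also count actions on the Cuntz algebras, as was done for poly-$\Z$ groups in \cite[Theorem 1.7]{IM}.

\begin{theorem}\label{Cuntz}
Let $m\geq1$, and let $G$ be an exact group such that $BG$ is homotopy equivalent to a finite complex and $H^*(BG)$ has no $m$-torsion.
Then $\alpha\mapsto[B\alpha]$ induces a bijection from the cocycle conjugacy classes in $\AOA(G,\cO_{m+1})$ onto $[BG,B\Aut(\cO_{m+1})]$.
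The number of these classes is $|\tilde H^{\mathrm{even}}(BG)\otimes\Z_m|$.
\end{theorem}

We now turn to the method.
Following Meyer and Nest \cite{MN}, let $\CI{G}$ be the localizing subcategory of $KK^G$ generated by the algebras induced from finite subgroups.
Membership in $\CI{G}$ is the strong form of the Baum--Connes conjecture.
Our uniqueness results come from the next theorem, which allows torsion and does not require nuclearity.

\begin{theorem}\label{BC}
Let $G$ be a poly-CE group.
Then every separable amenable $G$-$C^*$-algebra belongs to $\CI{G}$.
In particular, the Baum--Connes assembly map with coefficients in such an algebra is an isomorphism, and a $KK^G$-morphism between two such algebras is invertible as soon as its restrictions to all finite subgroups are.
\end{theorem}

Tu's theorem \cite{Tu} gives this conclusion for algebras over an amenable $G$-space.
A simple algebra has no such structure unless $G$ is amenable, so we have to supply one up to $KK^G$-equivalence.
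By a \textit{convex $G$-space} we mean a non-empty compact metrizable convex subset of a locally convex Hausdorff space, with an action of $G$ by affine homeomorphisms.
Our main technical result holds for all groups.

\begin{theorem}[Absorption Theorem]\label{absorption}
Let $G$ be a countable group, let $A$ be a separable amenable $G$-$C^*$-algebra, and let $X$ be a convex $G$-space.
Then the inclusion
$$\iota_A:A\to C(X)\otimes A,\qquad a\mapsto1\otimes a,$$
is a $KK^G$-equivalence.
\end{theorem}

The idea is the law of large numbers.
Amenability provides almost central, almost equivariant $A$-valued probability measures on $G$, whose values need not commute with each other.
We take $N$ such measures that almost commute mutually, sample $g_1,\dots,g_N\in G$ from them, and form the barycenter $\frac1N\sum_jg_jx_0\in X$.
Affine functions of the barycenter have variance $O(1/N)$, so that it behaves like a classical point of $X$.
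The sampling is implemented by an almost invariant vector in a Hilbert module that carries an exactly equivariant representation of $C(X)\otimes A$.
This is why we obtain a class in $KK^G$, and not merely in $E$-theory.

Several ingredients have precedents.
The asymptotic commutativity of averages is familiar from mean-field theory.
The closest dynamical result that we know is due to Gardella \cite{Ga1}, who finds an amenable commutative subalgebra in a tracial relative commutant and uses it to prove equivariant $\mathcal Z$-stability.
Convex $G$-spaces were used for the Novikov conjecture by Higson \cite{Hi} and by Skandalis, Tu and Yu \cite{STY}.
Describing $KK$-classes by asymptotically commuting paths of projections is in the spirit of \cite{DWW}.

In Section 2 we collect the results that we quote, and we derive Theorem \ref{main u} and the injectivity in Theorem \ref{main s} from Theorem \ref{BC}.
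Section 3 derives Theorem \ref{BC} from Theorem \ref{absorption}, which is proved in Section 4.
Surjectivity of $\cB$ is shown in Section 5.
Section 6 contains the proof of Theorem \ref{Cuntz}.

\section{Preliminaries}

Throughout, $G$ is a countable discrete group, $C^*$-algebras other than multiplier algebras and $\ell^\infty$-algebras are separable, and $\otimes$ is the minimal tensor product.
We compose $KK$-classes from right to left, like maps.
We often denote a $G$-$C^*$-algebra $(A,\alpha)$ by $A$ or by $\alpha$.

For a countable $G$-set $\Omega$, the Hilbert $A$-module $\ell^2(\Omega,A)$ has the inner product $\ip{\xi,\eta}=\sum_\omega\xi(\omega)^*\eta(\omega)$ and the $G$-action $(g\cdot\xi)(\omega)=\alpha_g(\xi(g^{-1}\omega))$.
The algebras $A$ and $\ell^\infty(\Omega)$ act on it by pointwise left multiplication, and these two actions commute.

By \cite[Theorem 3.2 and Remark 2.14]{OS}, the action $\alpha$ is \textit{amenable} if and only if the following holds.
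For all finite sets $F\subset A$ and $K\subset G$ and all $\varepsilon>0$, there is a finitely supported $\xi\in\ell^2(G,A)$ with $\|\xi\|\leq1$ and
\begin{equation}\label{QAP}
\|a\xi-\xi a\|<\varepsilon,\quad\|\ip{\xi,\xi}a-a\|<\varepsilon,\quad\|g\cdot\xi-\xi\|<\varepsilon,\qquad a\in F,\ g\in K.
\end{equation}
Amenability is invariant under cocycle conjugacy.
It passes to subgroups, extensions, inductive limits and invariant hereditary subalgebras \cite[Section 3]{OS}.
It also passes to the tensor product with any $G$-$C^*$-algebra, as one sees by tensoring $\xi$ with an almost invariant approximate unit.
A group with an amenable action on a non-zero unital $C^*$-algebra is exact \cite[Corollary 3.6]{OS}.

A cocycle morphism $(\varphi,u):(A,\alpha)\to(B,\beta)$ is an equivariant homomorphism $\varphi$ from $(A,\alpha)$ to a cocycle perturbation $(B,\beta^u)$, where $\beta^u_g=\Ad u_g\circ\beta_g$.
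Its $KK^G$-class is that of $\varphi$ followed by the canonical $KK^G$-equivalence from $\beta^u$ to $\beta$.

\begin{theorem}[{\cite[Theorems B, 5.5 and 6.2]{GS}}]\label{GS}
\begin{itemize}
\item[$(1)$] Every nuclear amenable $G$-$C^*$-algebra has an equivariant embedding into a stable Kirchberg algebra with an amenable outer action, such that the embedding is a $KK^G$-equivalence.
\end{itemize}
Let $\alpha$ and $\beta$ be amenable outer actions on Kirchberg algebras $A$ and $B$.
\begin{itemize}
\item[$(2)$] Every element of $KK^G(\alpha,\beta\otimes\id_\K)$ is the class of an injective cocycle morphism.
\item[$(3)$] Let $x\in KK^G(\alpha,\beta)$ be invertible.
Assume either that $A$ and $B$ are stable, or that they are unital and $x$ takes $[1_A]_0$ to $[1_B]_0$.
Then $x$ is the class of a cocycle conjugacy.
\end{itemize}
\end{theorem}

We use the triangulated structure from \cite{MN} on $KK^G$ and on the categories $KK^{G\ltimes Z}$ for locally compact $G$-spaces $Z$.
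A full subcategory is \textit{localizing} if it is closed under isomorphisms, suspensions, cones and countable direct sums.
It is then closed under retracts as well.
We write $\ip{B}$ for the localizing subcategory generated by $B$, and $\Res:KK^G\to KK$ for the forgetful functor.
Restriction, induction, inflation and tensoring with a fixed algebra are triangulated functors that preserve countable direct sums.

When $G$ is torsion-free, we choose a countable locally finite simplicial complex $Y$ as a model of $BG$, and denote its universal cover by $Z$.
We take $z_0\in Z$ to be a vertex.
The space $Z$ is a locally compact universal proper $G$-space.
Let
$$p^*:KK^G\to KK^{G\ltimes Z},\qquad A\mapsto C_0(Z)\otimes A,$$
be the pull-back functor.
Let $\ev$ be the functor that forgets the group action and takes the fiber at $z_0$, so that $\ev\circ p^*=\Res$.

\begin{theorem}[{\cite[Sections 4, 5 and 7]{MN}}]\label{MN}
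\begin{itemize}
\item[$(1)$] A morphism between objects of $\CI{G}$ is invertible if its restriction to each finite subgroup is invertible.
The Baum--Connes assembly map is an isomorphism for all coefficients in $\CI{G}$.
\end{itemize}
Assume that $G$ is torsion-free.
\begin{itemize}
\item[$(2)$] If $A\in\CI{G}$, then $p^*:KK^G(A,B)\to KK^{G\ltimes Z}(p^*A,p^*B)$ is bijective for every $B$.
\item[$(3)$] A morphism in $KK^{G\ltimes Z}$ is invertible if its image in $KK^Z$ is invertible.
\end{itemize}
\end{theorem}

Part (3) is the first assertion of (1) for the groupoid $G\ltimes Z$.
All algebras over this groupoid are proper, and so they lie in the corresponding subcategory $\ip{\mathcal{CI}}$.

Let $\cP$ be a principal $\Aut(A)$-bundle over $Y$.
We pull the associated $A$-bundle back to $Z$ and denote its $G\ltimes Z$-algebra of $C_0$-sections by $\cA_\cP$.
Since $Z$ is contractible, $\cA_\cP\cong C_0(Z)\otimes A$ as a $C_0(Z)$-algebra.
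We have $\cA_{\cP_\alpha}=p^*\alpha$.
The following form of Kirchberg's classification theorem is also used in \cite[Section 3]{Me}.

\begin{theorem}\label{Kirchberg}
Let $G$ be torsion-free and let $A$ be a stable Kirchberg algebra.
Two principal $\Aut(A)$-bundles $\cP$ and $\cQ$ over $Y$ are isomorphic if and only if $\cA_\cP\cong\cA_\cQ$ in $KK^{G\ltimes Z}$.
\end{theorem}

\begin{proof}
The action on $Z$ is free and proper.
By \cite[Theorem 3.4]{Kas}, the second condition therefore says that the two section algebras over $Y$ are $KK^Y$-equivalent.
These algebras are nuclear and have primitive ideal space $Y$.
They are also stable and $\cO_\infty$-stable: over a finite subcomplex this follows from \cite[Proposition 3.4 and Theorem 4.6]{HRW}, and both properties pass to ideals and countable inductive limits.
For such algebras, $KK^Y$-equivalence implies $C_0(Y)$-linear isomorphism (\cite[Folgerung 4.3]{Kir}, see also \cite{Gabe}).
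A $C_0(Y)$-linear isomorphism is the same as an isomorphism of the bundles.
\end{proof}

Cocycle conjugate actions are $KK^G$-equivalent, so Theorem \ref{Kirchberg} shows that $\cB$ is well defined.

\begin{lemma}\label{injective}
Let $G$ be torsion-free, let $A$ be a stable Kirchberg algebra, and suppose that $\alpha,\beta\in\AOA(G,A)$ belong to $\CI{G}$.
If $\cP_\alpha\cong\cP_\beta$, then $\alpha$ and $\beta$ are cocycle conjugate.
\end{lemma}

\begin{proof}
We have $p^*\alpha\cong p^*\beta$, and $p^*$ is fully faithful on $\CI{G}$ by Theorem \ref{MN},(2).
Hence $\alpha$ and $\beta$ are $KK^G$-equivalent, and Theorem \ref{GS},(3) applies.
\end{proof}

The injectivity in Theorem \ref{main s} follows at once from this lemma and Theorem \ref{BC}.

\begin{proof}[Proof of Theorem \ref{main u} assuming Theorem \ref{BC}]
Isomorphisms $\cP_{\salpha}\to\cP_{\sbeta}$ correspond to continuous maps $\Phi:Z\to\Aut(\sA)$ with
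\begin{equation}\label{hfp}
\Phi(gz)=\sbeta_g\circ\Phi(z)\circ(\salpha_g)^{-1},\quad\forall g\in G,\ \forall z\in Z.
\end{equation}
The base points are preserved exactly when $\Phi(z_0)=\id$.

Suppose that such a map $\Phi$ with $\Phi(z_0)=\id$ exists.
It gives an invertible class $y\in KK^{G\ltimes Z}(p^*\salpha,p^*\sbeta)$ with $\ev(y)=1$.
Since $G$ acts amenably on the unital algebra $A$, it is exact, and hence coarsely embeddable.
By Theorem \ref{BC}, both $\salpha$ and $\sbeta$ lie in $\CI{G}$.
Thus $y=p^*x'$ for an invertible $x'\in KK^G(\salpha,\sbeta)$, and $\Res x'=1$.
The equivariant Morita equivalences from $\alpha$ to $\salpha$ and from $\beta$ to $\sbeta$ have the same underlying $KK$-class.
Transporting $x'$ along them, we get an invertible $x\in KK^G(\alpha,\beta)$ with $\Res x=1$.
By Theorem \ref{GS},(3), it is the class of a cocycle conjugacy $(\theta,u)$, and $KK(\theta)=\Res x=1$.

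For the converse we argue as in \cite[Section 2]{IM}.
Let $\theta\circ\beta_g\circ\theta^{-1}=\alpha^u_g$ with $KK(\theta)=1$.
Put $W=\sum_hu_{h^{-1}}\otimes E_{h,h}\otimes1\in M(\sA)$, where the $E_{h,h}$ are the diagonal matrix units of $\K(\ell^2(G))$.
Then $W\salpha_g(W^*)=u_g\otimes1$, so the constant map with value $\gamma=(\theta^{-1}\otimes\id)\circ\Ad W$ satisfies \eqref{hfp}.
As $KK(\gamma)=1$, the automorphism $\gamma$ is asymptotically inner \cite{Ph}.
The unitary group of $M(\sA)$ is connected, so $\gamma$ is joined to $\id$ by a path in $\Aut(\sA)$.
The solutions of \eqref{hfp} are the sections of a fiber bundle over $Y$ with fiber $\Aut(\sA)$.
By the homotopy lifting extension property for the pair $(Y,[z_0])$, we can deform our section to one with $\Phi(z_0)=\id$.
\end{proof}

\section{The strong Baum--Connes conjecture via convex spaces}

Let $X$ be a compact metrizable $G$-space.
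We write the arrows of the transformation groupoid as pairs $(x,g)$, with range $x$ and source $g^{-1}x$.
A continuous real function $\psi$ on this groupoid is of \textit{negative type} if it vanishes on the units, is invariant under inversion, and satisfies
$\sum_{i,j}t_it_j\psi(\gamma_i^{-1}\gamma_j)\leq0$
whenever $\gamma_1,\dots,\gamma_n$ have a common range and $t_1,\dots,t_n$ are real numbers with sum $0$.

\begin{theorem}[Tu]\label{Tu}
If the transformation groupoid of $X$ has a proper function of negative type, then $C(X)\in\CI{G}$.
\end{theorem}

Indeed, such a function yields a proper action of the groupoid on a continuous field of affine Euclidean spaces \cite[Section 3]{Tu}.
By \cite[Th\'eor\`eme 9.3]{Tu}, the identity of $C(X)$ then factors in equivariant $KK$-theory through a proper algebra (see also \cite[Theorem 8.5]{MN}).
After forgetting the $C(X)$-structure, this exhibits $C(X)$ as a retract of a proper $G$-$C^*$-algebra, and those lie in $\CI{G}$ by \cite[Section 7]{MN}.

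The next lemma is essentially contained in \cite{STY}.

\begin{lemma}\label{convex}
If $G$ is coarsely embeddable, there is a convex $G$-space $X$ with $C(X)\in\CI{G}$.
\end{lemma}

\begin{proof}
Take $b$ and $\rho_\pm$ as in Definition \ref{polyCE}.
Let $X\subset\R^{G\times G}$ be the set of symmetric, conditionally negative definite kernels $k$ that vanish on the diagonal and satisfy
$$\rho_-(g^{-1}h)\leq k(g,h)\leq\rho_+(g^{-1}h),\quad\forall g,h\in G.$$
It contains the kernel $\|b(g)-b(h)\|^2$, and it is convex, compact and metrizable in the product topology.
The group acts on it affinely by $(sk)(g,h)=k(s^{-1}g,s^{-1}h)$.

Put $\psi(k,g)=k(e,g)$.
This function is continuous, and it is proper because $\psi(k,g)\geq\rho_-(g)$.
Moreover,
$$\psi\big((k,g)^{-1}(k,h)\big)=\psi(g^{-1}k,g^{-1}h)=k(g,h).$$
Hence $\psi$ is of negative type, and Theorem \ref{Tu} applies.
\end{proof}

Coarse embeddability passes to subgroups, to finite products, and from a subgroup of finite index to the whole group.

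\begin{lemma}\label{finite extension}
Let $n\geq1$, and let $N$ be a normal subgroup of finite index in $H$.
If $N$ is poly-CE of length at most $n$, then so is $H$.
\end{lemma}

\begin{proof}
Let $N_0\leq\cdots\leq N_n=N$ be a series as in Definition \ref{polyCE}.
The group $N_{n-1}$ has finitely many conjugates in $H$, and they are all normal in $N$.
Let $L$ be their intersection, which is normal in $H$.
Then $N/L$ embeds into a finite product of copies of $N/N_{n-1}$, and it has finite index in $H/L$.
Thus $H/L$ is coarsely embeddable, and
$L\cap N_0\leq\cdots\leq L\cap N_{n-1}=L\leq H$
is a series of the required kind.
\end{proof}

\begin{proof}[Proof of Theorem \ref{BC} assuming Theorem \ref{absorption}]
We use induction on the length $n\geq1$ of the series in Definition \ref{polyCE}.
Let $q:G\to Q=G/G_{n-1}$ be the quotient map, and let $A$ be an amenable $G$-$C^*$-algebra.
Consider the class of all $D\in KK^Q$ with $q^*D\otimes A\in\CI{G}$.
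It is localizing, and we claim that it contains $\CI{Q}$.

Let $F\leq Q$ be finite, let $D_0$ be an $F$-$C^*$-algebra, and put $H=q^{-1}(F)$.
Then
$$q^*(\Ind_F^QD_0)\otimes A\cong\Ind_H^G(q^*D_0\otimes A),$$
and the $H$-action on $q^*D_0\otimes A$ is amenable.
If $n=1$, the group $H$ is finite.
If $n\geq2$, it is poly-CE of length at most $n-1$ by Lemma \ref{finite extension}, and the induction hypothesis applies.
In both cases $q^*D_0\otimes A\in\CI{H}$.
Since $\Ind_H^G$ maps $\CI{H}$ into $\CI{G}$, the claim follows.

Lemma \ref{convex} gives a convex $Q$-space $X$ with $C(X)\in\CI{Q}$.
Regarding $X$ as a convex $G$-space, we get $C(X)\otimes A\in\CI{G}$, and so $A\in\CI{G}$ by Theorem \ref{absorption}.
The remaining assertions follow from Theorem \ref{MN},(1).
\end{proof}

\section{Proof of Theorem \ref{absorption}}

In this section $G$, $A$ and $X$ are as in Theorem \ref{absorption}.
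We fix a point $x_0\in X$, an enumeration $\{g_k\}_{k\geq1}$ of $G$ (possibly with repetitions), and a dense sequence $\{a_k\}_{k\geq1}$ in the unit ball of $A$.

\subsection{Step I}

We first construct almost independent $A$-valued measures on $G$.
For $\xi\in\ell^2(G,A)$ and $f\in\ell^\infty(G)$, put $\varphi_\xi(f)=\ip{\xi,f\xi}\in A$.
For $c\in A$ we have
\begin{equation}\label{commutator}
[\varphi_\xi(f),c]=\ip{\xi,f(\xi c-c\xi)}+\ip{c^*\xi-\xi c^*,f\xi}.
\end{equation}

For a $G$-set $\Omega$ and $\eta\in\ell^2(\Omega,A)$, define $\eta\diamond\xi\in\ell^2(\Omega\times G,A)$ by
$$(\eta\diamond\xi)(\omega,g)=\xi(g)\eta(\omega).$$
We let $G$ act diagonally on $\Omega\times G$.
For $F\in\ell^\infty(\Omega)$, $f\in\ell^\infty(G)$, $a\in A$ and $g\in G$, direct computation gives
\begin{align}
\ip{\eta\diamond\xi,(F\otimes f)(\eta\diamond\xi)}&=\ip{\eta,F\varphi_\xi(f)\eta},\label{d1}\\
a(\eta\diamond\xi)-(\eta\diamond\xi)a&=\eta\diamond(a\xi-\xi a)+(a\eta-\eta a)\diamond\xi,\label{d2}\\
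g\cdot(\eta\diamond\xi)&=(g\cdot\eta)\diamond(g\cdot\xi).\label{d3}
\end{align}
In particular, \eqref{d1} implies $\|\eta\diamond\xi\|\leq\|\eta\|\|\xi\|$.

Given a sequence $\{\xi_n\}_{n\geq1}$ in $\ell^2(G,A)$, we write $\varphi_n=\varphi_{\xi_n}$.
We define $V_{m,n}\in\ell^2(G^{\{m,\dots,n\}},A)$ for $m\leq n$ by $V_{m,m}=\xi_m$ and $V_{m,n}=V_{m,n-1}\diamond\xi_n$.

\begin{lemma}\label{choice}
There are finitely supported $\xi_n\in\ell^2(G,A)$ with $\|\xi_n\|\leq1$ such that each of the following elements has norm at most $2^{-n}$, for all $k\leq n$, all $m<n$, and all contractions $f,f'\in\ell^\infty(G)$:
\begin{itemize}
\item[$(1)$] $a_k\xi_n-\xi_na_k$ and $g_k\cdot\xi_n-\xi_n$,
\item[$(2)$] $\varphi_n(1)a_k-a_k$ and $[\varphi_n(f),a_k]$,
\item[$(3)$] $[\varphi_n(f),\varphi_m(f')]$,
\item[$(4)$] $\varphi_n(f)V_{m,n-1}-V_{m,n-1}\varphi_n(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
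Suppose that $\xi_1,\dots,\xi_{n-1}$ have been chosen.
Let $F\subset A$ consist of $a_1,\dots,a_n$, the elements $\xi_m(g)^*\xi_m(g)$ with $m<n$ and $g\in G$, the entries of the vectors $V_{m,n-1}$ with $m<n$, and the adjoints of all these.
This set is finite because the vectors involved are finitely supported.
Take $\xi_n$ as in \eqref{QAP} for $F$, for $K=\{g_1,\dots,g_n\}$, and for some $\varepsilon>0$.
By \eqref{commutator}, we have $\|[\varphi_n(f),c]\|\leq2\varepsilon$ for all $c\in F$ and all contractions $f$.
Each element listed in the statement therefore has norm at most $C\varepsilon$, where $C$ depends only on the sizes of the supports of $\xi_1,\dots,\xi_{n-1}$.
It suffices to take $\varepsilon$ small enough.
\end{proof}

We fix such a sequence.
For $N\geq1$, put
$$J_N=\{N+1,\dots,2N\},\qquad E_N=\ell^2(G^{J_N},A),\qquad V_N=V_{N+1,2N}\in E_N.$$
Then $\|V_N\|\leq1$.
Repeated use of \eqref{d2}, \eqref{d3} and Lemma \ref{choice},(1) gives
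\begin{equation}\label{central}
\|a_kV_N-V_Na_k\|\leq2^{-N},\qquad\|g_k\cdot V_N-V_N\|\leq2^{-N},\qquad k\leq N.
\end{equation}

\begin{lemma}\label{independence}
Let $I\subset J_N$, and let $f_j\in\ell^\infty(G)$ for $j\in J_N$ be contractions with $f_j=1$ for $j\notin I$.
Then, for $k\leq N$,
$$\Big\|\ip{V_N,(f_{N+1}\otimes\cdots\otimes f_{2N})V_N}a_k-a_k\prod_{j\in I}\varphi_j(f_j)\Big\|\leq2^{1-N},$$
where the product is taken in increasing order of $j$.
\end{lemma}

\begin{proof}
Let $m<n$, and let $F$ be a contraction in $\ell^\infty(G^{\{m,\dots,n-1\}})$.
By \eqref{d1} and Lemma \ref{choice},(4),
$$\|\ip{V_{m,n},(F\otimes f_n)V_{m,n}}-\ip{V_{m,n-1},FV_{m,n-1}}\varphi_n(f_n)\|\leq2^{-n}.$$
Hence the inner product in the statement is within $2^{-N}$ of
$\varphi_{N+1}(f_{N+1})\cdots\varphi_{2N}(f_{2N})$.
We multiply this product by $a_k$ on the right, and move $a_k$ to the left one factor at a time.
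If $j\in I$, we replace $\varphi_j(f_j)a_k$ with $a_k\varphi_j(f_j)$.
If $j\notin I$, we replace $\varphi_j(1)a_k$ with $a_k$.
All factors are contractions, so by Lemma \ref{choice},(2) the $j$th step costs at most $2^{-j}$.
The sum of these errors is less than $2^{-N}$.
\end{proof}

\subsection{Step II}

Since $G$ acts affinely on $X$, the barycenter map
$$b_N:G^{J_N}\to X,\qquad b_N((h_j)_j)=\frac1N\sum_{j\in J_N}h_jx_0,$$
is equivariant.
For $f\in C(X)$, let $\sigma_N(f)$ be multiplication by $f\circ b_N$ on $E_N$.
Then $\sigma_N$ is a unital equivariant representation of $C(X)$ that commutes with the left action of $A$.
The following lemma is the law of large numbers that we need.

\begin{lemma}\label{LLN}
Let $f:X\to[-1,1]$ be continuous and affine.
There are self-adjoint contractions $m_N\in A$ with $\|m_{N+1}-m_N\|\to0$ such that, for every $a\in A$,
$$\|[m_N,a]\|\to0,\qquad\|\ip{V_N,V_N}a-a\|\to0,\qquad\|(\sigma_N(f)V_N-V_Nm_N)a\|\to0.$$
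\end{lemma}

\begin{proof}
Put $f_0(g)=f(gx_0)$, $c_j=\varphi_j(f_0)$ and $m_N=\frac1N\sum_{j\in J_N}c_j$.
The identity
$$(N+1)(m_{N+1}-m_N)=c_{2N+1}+c_{2N+2}-c_{N+1}-m_N$$
gives $\|m_{N+1}-m_N\|\leq4/(N+1)$.
Lemma \ref{choice},(2) gives $[m_N,a]\to0$.

As $f$ is affine, $\sigma_N(f)=\frac1N\sum_{j\in J_N}f^{(j)}$, where $f^{(j)}$ denotes $f_0$ applied to the $j$th coordinate.
Let $k\leq N$.
Lemma \ref{independence} with $I=\emptyset$ and with $I=\{j\}$ yields
$$\|\ip{V_N,V_N}a_k-a_k\|\leq2^{1-N},\qquad\|\ip{V_N,\sigma_N(f)V_N}a_k-a_km_N\|\leq2^{1-N}.$$
For $i\neq j$, the same lemma with $I=\{i,j\}$, together with Lemma \ref{choice},(3), yields
$$\|\ip{V_N,f^{(i)}f^{(j)}V_N}a_k-a_kc_ic_j\|\leq3\cdot2^{-N}.$$
For each of the $N$ pairs with $i=j$, the left-hand side is at most $2$.
Averaging over all $N^2$ pairs, we obtain
$$\|\ip{V_N,\sigma_N(f)^2V_N}a_k-a_km_N^2\|\leq3\cdot2^{-N}+\frac2N.$$
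By density, for all $a\in A$ we now have
\begin{equation}\label{moments}
\ip{V_N,\sigma_N(f)^lV_N}a-am_N^l\to0,\qquad l=0,1,2.
\end{equation}

Write $M_l=\ip{V_N,\sigma_N(f)^lV_N}$ and $\zeta_N=(\sigma_N(f)V_N-V_Nm_N)a$.
Then
$$\ip{\zeta_N,\zeta_N}=a^*(M_2-M_1m_N-m_NM_1+m_NM_0m_N)a.$$
By \eqref{moments} and the asymptotic centrality of $m_N$, each of the four elements
$$a^*M_2a,\quad a^*M_1m_Na,\quad a^*m_NM_1a,\quad a^*m_NM_0m_Na$$
equals $a^*am_N^2+o(1)$.
Thus $\|\zeta_N\|\to0$.
\end{proof}

Let $E=\bigoplus_{N\geq1}E_N$, a countably generated $G$-Hilbert $A$-module, and let $\sigma=\bigoplus_N\sigma_N$.
We define a norm continuous path $V:(0,\infty)\to E$ by $V(t)=V_1$ for $t\leq1$ and
$$V(N+s)=\sqrt{1-s}\,V_N+\sqrt s\,V_{N+1},\qquad N\geq1,\ 0\leq s\leq1.$$
The two terms lie in orthogonal summands, so $\|V(t)\|\leq1$.
We view $V(t)$ as the compact operator $A\to E$, $c\mapsto V(t)c$.

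We write $S\approx T$ if $\|S(t)-T(t)\|\to0$ as $t\to\infty$.
By \eqref{central} and Lemma \ref{LLN},
\begin{equation}\label{path1}
aV\approx Va,\qquad g\cdot V\approx V,\qquad V^*Va\approx a,\qquad a\in A,\ g\in G.
\end{equation}
For $f$ as in Lemma \ref{LLN}, put $m(t)=m_{\lfloor t\rfloor}$ for $t\geq1$.
Since $m_{N+1}-m_N\to0$, we also have
\begin{equation}\label{path2}
\sigma(f)Va\approx Vma,\qquad ma\approx am,\qquad a\in A.
\end{equation}

\subsection{Step III}

Put $SA=C_0((0,\infty),A)$ and $\chi(t)=\min\{t,1\}$.
The algebra $C(X)\otimes A$ acts equivariantly on the Hilbert $SA$-module $\mathcal E=C_0((0,\infty),E)$ by $f\otimes a\mapsto\sigma(f)a$.
The compact operators on $\mathcal E$ form the algebra $C_0((0,\infty),\K(E))$.
Let
$$P(t)=\chi(t)V(t)V(t)^*.$$

\begin{lemma}\label{cycle}
The module $\mathcal E$ and the operator $2P-1$ form an odd equivariant Kasparov cycle.
They therefore define a class $\kappa\in KK^G_1(C(X)\otimes A,SA)$.
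\end{lemma}

\begin{proof}
We have to show that $[P,d]$, $(P^2-P)d$ and $(g\cdot P-P)d$ are compact for $d\in C(X)\otimes A$ and $g\in G$.
These are norm continuous functions with values in $\K(E)$, and they tend to $0$ as $t\to0$.
It remains to check that they tend to $0$ as $t\to\infty$.

By \eqref{path1} and its adjoint, we have $g\cdot P\approx P$ and
$$Pa\approx VaV^*\approx aP,\qquad(P^2-P)a\approx V(V^*V-1)aV^*\approx0.$$
Since $\sigma(f)$ commutes with $a$, this settles the second and third conditions.

If $f$ is as in Lemma \ref{LLN}, then \eqref{path2} gives
$$\sigma(f)Pa\approx\sigma(f)VaV^*\approx VmaV^*.$$
Applying this to $a^*$, we get
$$P\sigma(f)a=Pa\sigma(f)\approx aP\sigma(f)=(\sigma(f)Pa^*)^*\approx VamV^*.$$
Thus $[P,\sigma(f)]a\approx0$ for every $a\in A$.
The functions $f\in C(X)$ with this property form a closed unital subalgebra, because
$$[P,\sigma(ff')]a=[P,\sigma(f)]a\,\sigma(f')+\sigma(f)[P,\sigma(f')]a.$$
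Continuous real affine functions separate the points of $X$, so this subalgebra is $C(X)$ by the Stone--Weierstrass theorem.
Finally,
$$[P,\sigma(f)a]=[P,\sigma(f)]a+\sigma(f)[P,a]\approx0$$
for all $f\in C(X)$ and $a\in A$, which gives the first condition.
\end{proof}

Let $\tau_A\in KK^G_1(A,SA)$ be the class of the module $SA$, with $A$ acting by left multiplication and with the operator $2\chi-1$.
It is the exterior product of $1_A$ with a generator of $KK_1(\C,C_0(0,\infty))$.
Hence it is invertible by Bott periodicity.

\begin{lemma}\label{retraction}
We have $\kappa\circ\iota_A=\tau_A$.
\end{lemma}

\begin{proof}
For $s\in[0,1]$, define adjointable operators $W_s(t):A\to A\oplus E$ by
$$W_s(t)c=(\sqrt{1-s}\,c,\ \sqrt s\,V(t)c),$$
and put $P_s=\chi W_sW_s^*$.
This is an operator on $C_0((0,\infty),A\oplus E)$, on which $A$ acts by left multiplication.
For $a\in A$, the functions $aP_s$ and $P_sa$ are norm continuous, take compact values, and tend to $0$ as $t\to0$.
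The relations \eqref{path1} hold with $W_s$ in place of $V$.
The computation in the second paragraph of the previous proof therefore shows that $2P_s-1$ defines an odd equivariant Kasparov cycle from $A$ to $SA$.

The map $s\mapsto P_s$ is norm continuous, with $P_0=\chi\oplus0$ and $P_1=0\oplus P$.
A cycle whose operator is $-1$ is degenerate.
So we have an operator homotopy between cycles that represent $\tau_A$ and $\kappa\circ\iota_A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{absorption}]
By Lemma \ref{retraction}, the class $\tau_A^{-1}\circ\kappa$ is a left inverse of $\iota_A$.
Thus $A$ is a retract of $B=C(X)\otimes A$ in $KK^G$.
The morphism $\iota_D:D\to C(X)\otimes D$ is natural in $D\in KK^G$, since it is an exterior product with the unit map $\C\to C(X)$.
It follows that the morphism $\iota_A$ is a retract of the morphism $\iota_B$.

Now $\iota_B$ is induced by the second projection $X\times X\to X$.
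This projection is an equivariant homotopy equivalence: the diagonal is a section, and
$(x,y)\mapsto((1-s)x+sy,y)$ deforms $X\times X$ equivariantly onto the diagonal.
Hence $\iota_B$ is invertible, and so is its retract $\iota_A$.
\end{proof}

\section{Dynamical realization theorem}

Meyer's proof of surjectivity \cite[Section 3]{Me} uses a proper algebra that is $KK^G$-equivalent to $\C$, which need not exist for our groups.
We instead build the action by attaching free cells, as in the usual proof of Brown representability (compare \cite[Section 6]{MN}).

Let $\cN$ be the class of objects of $KK^G$ that are isomorphic to nuclear amenable $G$-$C^*$-algebras.

\begin{lemma}\label{N}
For every countable group $G$, the class $\cN$ is localizing.
\end{lemma}

\begin{proof}
It is clearly closed under suspensions and countable direct sums.
Let $x$ be a morphism between objects of $\cN$.
By Theorem \ref{GS},(1) and (2), it is isomorphic to the class of a cocycle morphism $(\varphi,u):(A,\alpha)\to(B,\beta)$ between amenable actions on Kirchberg algebras.
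Hence it is isomorphic to the class of the equivariant homomorphism $\varphi:(A,\alpha)\to(B,\beta^u)$.
The mapping cone of $\varphi$ is an extension of $A$ by $SB$, so it is nuclear and amenable.
\end{proof}

For a $C^*$-algebra $D$, let $\Ind D=c_0(G)\otimes D$ with the translation action, and let $j_D:D\to\Ind D$ be the inclusion of the summand at $e$.
Induction is left adjoint to restriction \cite[Section 3]{MN}.
That is, $x\mapsto\Res(x)\circ j_D$ is a bijection $KK^G(\Ind D,B)\to KK(D,B)$, and the same holds for $KK^{G\ltimes Z}$ and $KK^Z$.

\begin{lemma}\label{cells}
Let $G$ be torsion-free, and let $\cA$ be a $G\ltimes Z$-algebra that is isomorphic to $C_0(Z)\otimes A$ as a $C_0(Z)$-algebra.
Then there is $B\in\ip{\Ind A}\subset KK^G$ with $p^*B\cong\cA$ in $KK^{G\ltimes Z}$.
\end{lemma}

\begin{proof}
Put $h(B)=KK^{G\ltimes Z}(p^*B,\cA)$.
This is a cohomological functor on $KK^G$ that turns countable direct sums into products.
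For $u\in h(B)$ and a $KK^G$-morphism $x$ into $B$, we abbreviate $u\circ p^*x$ to $ux$.
We have $\ev(u)\in KK(B,A)$ and $\ev(ux)=\ev(u)\Res(x)$.

As $Z$ is contractible, homotopy invariance of representable $KK$-theory \cite[Section 2]{Kas} shows that evaluation at $z_0$ is a bijection
\begin{equation}\label{contractible}
KK^Z(C_0(Z)\otimes D,C_0(Z)\otimes D')\to KK(D,D')
\end{equation}
for all $D$ and $D'$.
Together with the adjunction, this shows that
\begin{equation}\label{free}
h(\Ind D)\to KK(D,A),\qquad u\mapsto\ev(u)j_D,
\end{equation}
is bijective.

We construct objects $B_n\in\ip{\Ind A}$ and elements $u_n\in h(B_n)$, $s_n\in KK(A,B_n)$ and $\phi_n\in KK^G(B_n,B_{n+1})$ such that, with $r_n=\ev(u_n)$,
\begin{equation}\label{tower}
r_ns_n=1_A,\qquad u_{n+1}\phi_n=u_n,\qquad\Res\phi_n=s_{n+1}r_n.
\end{equation}
We start with $B_0=\Ind A$, $s_0=j_A$, and the element $u_0$ that corresponds to $1_A$ under \eqref{free}.

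Suppose that $B_n$, $u_n$ and $s_n$ are given, and put $D=\Res B_n$.
Then $D\in\ip{A}$, and hence $\Ind D\in\ip{\Ind A}$.
Let $k_n\in KK^G(\Ind D,B_n)$ be determined by $\Res(k_n)j_D=1-s_nr_n$, and form an exact triangle
$$\Ind D\xrightarrow{k_n}B_n\xrightarrow{\phi_n}B_{n+1}\longrightarrow(\Ind D)[1].$$
Since $\ev(u_nk_n)j_D=r_n(1-s_nr_n)=0$, we get $u_nk_n=0$ from \eqref{free}.
Thus $u_n=u_{n+1}\phi_n$ for some $u_{n+1}\in h(B_{n+1})$.
Put $s_{n+1}=\Res(\phi_n)s_n$.
Then $r_{n+1}s_{n+1}=r_ns_n=1_A$.
From $\phi_nk_n=0$ we get $\Res(\phi_n)(1-s_nr_n)=0$, which is the last relation in \eqref{tower}.

Let $B$ be the homotopy colimit of $(B_n,\phi_n)$, that is, the cone of the endomorphism $1-\bigoplus_n\phi_n$ of $\bigoplus_nB_n$.
It lies in $\ip{\Ind A}$, and there is $u\in h(B)$ that restricts to $u_n$ on each $B_n$.
For every $C^*$-algebra $D'$ we have the Milnor sequence
$$0\to{\varprojlim}^1KK_1(B_n,D')\to KK(B,D')\to\varprojlim KK(B_n,D')\to0.$$
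By \eqref{tower}, the maps $r_n^*$ embed the constant system $KK_*(A,D')$ into the system $KK_*(B_n,D')$, and the quotient system has zero connecting maps.
Hence the ${\varprojlim}^1$-term vanishes, and $\ev(u)^*:KK(A,D')\to KK(B,D')$ is bijective.
By the Yoneda lemma, $\ev(u)$ is invertible.
By \eqref{contractible}, the class $u$ is invertible in $KK^Z$, and so it is invertible in $KK^{G\ltimes Z}$ by Theorem \ref{MN},(3).
\end{proof}

The next theorem completes the proof of Theorem \ref{main s}.

\begin{theorem}[Dynamical Realization Theorem]\label{DRT}
Let $G$ be a countable torsion-free group, let $A$ be a stable Kirchberg algebra, and let $\cP$ be a principal $\Aut(A)$-bundle over $BG$.
Then there is $\alpha\in\AOA(G,A)$ that belongs to $\CI{G}$ and satisfies $\cP_\alpha\cong\cP$.
Such an action is unique up to cocycle conjugacy.
\end{theorem}

\begin{proof}
Lemma \ref{cells} gives $B\in\ip{\Ind A}\subset\CI{G}$ with $p^*B\cong\cA_\cP$.
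The algebra $\Ind A$ is nuclear and amenable, so $B\in\cN$ by Lemma \ref{N}.
By Theorem \ref{GS},(1), we may take $B$ to be a stable Kirchberg algebra with an amenable outer action.
Evaluation at $z_0$ shows that $B$ is $KK$-equivalent to $A$, and hence isomorphic to $A$ by the Kirchberg--Phillips theorem \cite{Ph}.
We thus obtain $\alpha\in\AOA(G,A)$ in $\CI{G}$ with $p^*\alpha\cong\cA_\cP$.
Theorem \ref{Kirchberg} gives $\cP_\alpha\cong\cP$.
Uniqueness is Lemma \ref{injective}.
\end{proof}

\begin{cor}\label{remaining}
For a countable torsion-free group $G$, the following are equivalent.
\begin{itemize}
\item[$(1)$] Conjecture \ref{conj s} holds for $G$ and every stable Kirchberg algebra.
\item[$(2)$] All amenable outer $G$-actions on $\cO_2\otimes\K$ are cocycle conjugate.
\item[$(3)$] Every nuclear amenable $G$-$C^*$-algebra belongs to $\CI{G}$.
\end{itemize}
\end{cor}

\begin{proof}
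Theorem \ref{DRT} shows that (3) implies (1).
For any action $\alpha$ on $\cO_2\otimes\K$, we have $p^*\alpha\cong0$ by Theorem \ref{MN},(3).
So all such actions give isomorphic bundles, and (1) implies (2).

Assume (2).
By Theorem \ref{GS},(1) and the Kirchberg--Phillips theorem, each $C\in\cN$ with $\Res C\cong0$ is represented by an amenable outer action on $\cO_2\otimes\K$.
The zero object is one such $C$, so all of them are zero in $KK^G$.
Now let $A$ be nuclear and amenable.
Lemma \ref{cells} and Theorem \ref{MN},(2) give $B\in\ip{\Ind A}$ and $x\in KK^G(B,A)$ such that $\Res x$ is invertible.
The cone $C$ of $x$ lies in $\cN$ and satisfies $\Res C\cong0$.
Hence $x$ is invertible, and (3) holds.
\end{proof}

\begin{cor}
Let $G$ be a torsion-free poly-CE group acting amenably on a $C^*$-algebra $A$ that satisfies the UCT.
Then $A\rtimes_rG$ satisfies the UCT.
\end{cor}

\begin{proof}
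Apply Lemma \ref{cells} to $p^*A$.
By Theorem \ref{BC} and Theorem \ref{MN},(2), the resulting object $B\in\ip{\Ind A}$ is $KK^G$-equivalent to $A$.
Since $(\Ind A)\rtimes_rG\cong A\otimes\K(\ell^2(G))$, we get $A\rtimes_rG\in\ip{A}$.
This subcategory is contained in the bootstrap class.
\end{proof}

\begin{remark}\label{necessary}
Neither of the two hypotheses in Conjecture \ref{conj s} can be dropped.

(1) Let $G$ be torsion-free and non-amenable.
The Bernoulli shift gives an outer action on $A\cong A\otimes\bigotimes_G\cO_\infty$ with an invariant state $\omega$.
This action is not amenable, since otherwise the finitely supported positive definite functions $g\mapsto\omega(\ip{\xi,g\cdot\xi})$, with $\xi$ as in \eqref{QAP}, would approximate $1$.
By Theorem \ref{DRT}, it has the same bundle as some amenable outer action.
So the bundle does not classify all outer actions.

(2) Suppose that $G$ has a subgroup $H$ of prime order, and let $\lambda$ be a non-trivial character of $H$.
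The element $2-\lambda$ of $R(H)=KK^H(\C,\C)$ has dimension one and is not a unit.
Inducing it to $G$ gives an endomorphism of $c_0(G/H)$ that is invertible in $KK$ but does not act invertibly on $K_0(c_0(G/H)\rtimes G)=R(H)$.
By Lemma \ref{N} and Theorem \ref{GS},(1), its cone and the zero object are represented by amenable outer actions on $\cO_2\otimes\K$, and these are not cocycle conjugate.
On the other hand, $[BG,B\Aut(\cO_2\otimes\K)]$ is a single point, because all homotopy groups of $\Aut(\cO_2\otimes\K)$ vanish \cite{D07}.
\end{remark}

\section{The Cuntz algebra case}

We first treat strongly self-absorbing algebras, since we need a model action on $\cO_\infty$.
For groups with the Haagerup property the following theorem is due to Gabe and Szab\'o \cite[Section 6]{GS}.
Theorem \ref{BC} removes that assumption.

\begin{theorem}\label{ssa}
Let $G$ be a countable torsion-free exact group, and let $D$ be a strongly self-absorbing Kirchberg algebra.
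Then there is exactly one amenable outer $G$-action on $D$ up to cocycle conjugacy.
\end{theorem}

\begin{proof}
Since $G$ is exact, it acts amenably on a compact metrizable space.
The space $X$ of probability measures on that space is a contractible amenable $G$-space \cite[Proposition 3.5]{OS}.
We apply Theorem \ref{GS},(1) to $C(X)\otimes D$, with the trivial action on $D$.
We get an amenable outer action on a stable Kirchberg algebra $B$, and the image $q\in B$ of the unit is invariant.
The action on the full corner $qBq$ is again amenable and outer.
The unital map $D\to qBq$ is a $KK$-equivalence, so $qBq\cong D$.
This proves existence.

Let $\alpha,\beta\in\AOA(G,D)$.
The two factor embeddings of $(D,\alpha)$ and $(D,\beta)$ into $(D\otimes D,\alpha\otimes\beta)$ are unital and equivariant, and they are $KK$-equivalences \cite{DW}.
By Theorem \ref{BC}, they are $KK^G$-equivalences.
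Theorem \ref{GS},(3) now shows that $\alpha$ and $\beta$ are cocycle conjugate.
\end{proof}

We quote two facts about a finite complex $Y$ whose cohomology has no $m$-torsion.
First, $|[Y,B\Aut(\cO_{m+1})]|=|\tilde H^{\mathrm{even}}(Y)\otimes\Z_m|$ by work of Dadarlat \cite{D12} and Izumi--Sogabe \cite{IS} (see \cite[Theorem 7.1]{IM}).
Second, two locally trivial continuous fields of $\cO_{m+1}$ over $Y$ are isomorphic if their stabilizations are \cite[Lemma 7.2]{IM}.

\begin{proof}[Proof of Theorem \ref{Cuntz}]
The group $G$ is torsion-free, and we may take $Y$ to be a finite complex.
By the second fact and Theorem \ref{Kirchberg}, two principal $\Aut(\cO_{m+1})$-bundles $\cP$ and $\cQ$ over $Y$ are isomorphic if and only if $\cA_\cP\cong\cA_\cQ$ in $KK^{G\ltimes Z}$.
In particular, the map in the statement is well defined.

Let $\alpha,\beta\in\AOA(G,\cO_{m+1})$ with $\cP_\alpha\cong\cP_\beta$.
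An isomorphism of the bundles gives an invertible class from $p^*\alpha$ to $p^*\beta$ whose value at $z_0$ is the class of an automorphism.
By Theorem \ref{BC} and Theorem \ref{MN},(2), it comes from an invertible element of $KK^G(\alpha,\beta)$, and this element preserves the class of the unit.
Hence $\alpha$ and $\beta$ are cocycle conjugate.

Now let $\cP$ be any principal $\Aut(\cO_{m+1})$-bundle.
Theorem \ref{DRT} gives an amenable outer action $\beta$ on $\cO_{m+1}\otimes\K$ with $p^*\beta\cong\cA_\cP$ in $KK^{G\ltimes Z}$.
The unit section of $\cA_\cP$ then defines $y\in KK^{G\ltimes Z}(p^*\C,p^*\beta)$ such that $\ev(y)$ generates $K_0(\cO_{m+1}\otimes\K)=\Z_m$.

Let $\mu$ be the action on $\cO_\infty$ given by Theorem \ref{ssa}.
The unit map $\C\to\cO_\infty$ becomes invertible under $p^*$ by Theorem \ref{MN},(3), and $\mu\in\CI{G}$ by Theorem \ref{BC}.
By Theorem \ref{MN},(2), there is therefore $x\in KK^G(\mu,\beta)$ that takes $[1]_0$ to $\ev(y)$.
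After replacing $\beta$ with $\beta\otimes\id_\K$, we may represent $x$ by an injective cocycle morphism $(\varphi,u)$.

The projection $q=\varphi(1)$ is non-zero and $\beta^u$-invariant, and its class generates $\Z_m$.
So the corner $q(\cO_{m+1}\otimes\K)q$ is isomorphic to $\cO_{m+1}$.
The restriction $\alpha$ of $\beta^u$ to this corner is amenable, outer and $KK^G$-equivalent to $\beta$.
Thus $p^*\alpha\cong\cA_\cP$, and so $\cP_\alpha\cong\cP$.
This proves bijectivity, and the first quoted fact gives the number of classes.
\end{proof}

\end{document}
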